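\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\TT}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}\newcommand{\cL}{\mathcal L}\newcommand{\cW}{\mathcal W}\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}\newcommand{\fd}{\mathfrak d}\newcommand{\ve}{\varepsilon}
\newcommand{\pint}{\pi_{\operatorname{int}}}
\DeclareMathOperator{\wid}{wd}\DeclareMathOperator{\dist}{dist}

\title{Superdiffusion in quasicrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the planar Lorentz gas whose scatterers are discs of fixed radius centred at the points of a cut-and-project set, such as the vertices of a Penrose tiling. For every sufficiently small radius this gas has infinite corridors in at least two directions. We prove that, whenever it has two such corridors, the particle trajectory divided by $\sqrt{t\log t}$ converges to a Brownian motion whose covariance is an explicit sum over the corridors. The theorem holds for each individual quasicrystal and every absolutely continuous initial distribution. It involves no low-density limit and no Diophantine condition. The proof rests on an energy inequality for the deterministic dynamics, which replaces the spectral gap available for periodic scatterers.
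\end{abstract}

\maketitle

\section{Introduction}

\subsection{The setting}
Place an open disc of radius $\rho$ at each point of a set $\cP\subset\R^2$, and assume that the closures of these scatterers are disjoint. A particle moves with unit speed in their complement $\cK_\rho$ and is reflected specularly at the boundary. We write $(q(t),v(t))\in\mathrm T^1(\cK_\rho)$ for its position and velocity. The basic problem is to describe $q(t)$ for large $t$ when the initial condition is random.

For periodic $\cP$ the answer is known. If the free paths are bounded, the motion is diffusive \cite{BS}. If there are infinite corridors, the correct scale is $\sqrt{t\log t}$. This was predicted by Bleher \cite{Bl} and proved by Sz\'asz and Varj\'u \cite{SV}; the invariance principle is due to Dolgopyat and Chernov \cite{DC}. These proofs take place on the compact quotient of the billiard by its periods.

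For quasicrystals, Marklof and Str\"ombergsson found the law of the free path in the limit $\rho\to0$ \cite{MS1}, and later the limiting flight process \cite{MS2}. For lattices that process is superdiffusive \cite{MT}. The problem of transport in a quasicrystal at fixed $\rho$ was raised by Sz\'asz \cite{Sz}. Kraemer, Sanders and Schmiedeberg \cite{KS,KSS} discovered that quasiperiodic gases have corridors when $\rho$ is small, and predicted a logarithmic correction to diffusion. Rigorous work on aperiodic gases of fixed radius includes ergodicity, recurrence and mixing \cite{Le,LT,TZ,CL}, and diffusion for local perturbations of periodic gases with finite horizon \cite{DSV}; see also the survey \cite{DL}. We know of no earlier limit law for the displacement in a non-periodic quasicrystal with corridors. The purpose of this paper is to prove one.

\subsection{Cut-and-project sets and their corridors}
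We use the framework of \cite{MS1}. Let $\pi$ and $\pint$ be the projections of $\R^2\times\R^m$ onto its two factors, let $\cL$ be a lattice in this space, and let $\cA$ be the closure of $\pint(\cL)$. A window $\cW\subset\cA$ determines the set
\[
\cP=\cP(\cW,\cL)=\{\pi(y): y\in\cL,\ \pint(y)\in\cW\}.
\]
Throughout, $\cW$ is bounded, open and non-empty, and there is $\gamma>0$ such that
\begin{equation}\label{plump}
\cW\cap B(y,r)\text{ contains a ball of $\cA$ of radius }\gamma r\qquad(y\in\cW,\ 0<r<1).
\end{equation}
This holds for Lipschitz domains and for finite unions of open convex sets. We write $\fd$ for the density of $\cP$.

A \emph{corridor} in direction $v\in\mathrm S^1$ is a maximal strip of positive width, parallel to $v$, which meets no scatterer. Set
\begin{equation}\label{wdef}
w(v)=\lim_{R\to\infty}\frac1{2R}\sum(\text{width})^2,
\end{equation}
where the sum runs over the corridors in direction $v$ which meet $B(0,R)$. We show in Section \ref{basic} that the limit exists, and that only finitely many directions carry corridors. Define
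\begin{equation}\label{Sigma}
\Sigma=\frac1{2\pi(1-\pi\rho^2\fd)}\sum_{v\in\mathrm S^1}w(v)\,v\otimes v .
\end{equation}
This matrix is positive definite exactly when there are two non-parallel corridors. That is the case for all small $\rho$, by Proposition \ref{small}.

\subsection{The superdiffusive limit}
Given a probability measure $\Lambda$ on $\mathrm T^1(\R^2)$, let $\Lambda^{(s)}$ be its image under $(q,v)\mapsto(sq,v)$.

\begin{thm}\label{main}
Let $\cP$ be a cut-and-project set as above, and fix a radius $\rho$ for which there are two non-parallel corridors. Let $(q(0),v(0))$ have any absolutely continuous distribution on $\mathrm T^1(\cK_\rho)$. Then, as $t\to\infty$, the process
\[
Q_t(u)=\frac{q(ut)-q(0)}{\sqrt{t\log t}},\qquad 0\le u\le1,
\]
converges in distribution in $\mathrm C([0,1],\R^2)$ to a Brownian motion $\mathbf B$ with covariance matrix $\Sigma$.

Moreover, for any absolutely continuous probability measure $\Lambda$ on $\mathrm T^1(\R^2)$, any bounded continuous functional $f$ and any $s_0>0$,
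\[
\int_{\mathrm T^1(\cK_\rho)}\bigl(f(Q_t)-\E f(\mathbf B)\bigr)\,d\Lambda^{(s)}\to0\qquad\text{uniformly over }s\ge s_0 .
\]
\end{thm}

There is no average over the configuration, and the particle may start in an arbitrarily small region. At the other extreme, the choice $s=\sqrt{t\log t}$ says that a macroscopic cloud of particles obeys the heat equation. We do not treat the case where all corridors are parallel, or dimensions above two.

The theorem will be derived from its analogue at collision times. Let $M_p$ be the set of outgoing unit vectors on the boundary of the scatterer at $p$, let $M=\bigsqcup_pM_p$, and let $F:M\to M$ be the collision map. We normalise its invariant Liouville measure $\mu$ so that each restriction $\mu_p=\mu|_{M_p}$ is a probability measure. Define $X_n(x)\in\cP$ by $F^nx\in M_{X_n(x)}$, and put
\[
R_n=\sqrt{n\log n},\qquad \bar\tau=\frac{1-\pi\rho^2\fd}{2\rho\fd}.
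\]

\begin{thm}\label{discrete}
Under the hypotheses of Theorem \ref{main}, the law under $\mu_p$ of the linearly interpolated process $u\mapsto(X_{uN}-p)/R_N$ converges, as $N\to\infty$, to Brownian motion with covariance $\bar\tau\Sigma$. The convergence is uniform over $p\in\cP$.
\end{thm}

\subsection{An energy inequality for the Lorentz gas}
The sequence $X_n$ is not a Markov chain. Nevertheless it satisfies the two basic estimates of parabolic regularity theory.

\begin{thm}\label{tools}
Assume the hypotheses of Theorem \ref{main}. For $f\in\ell^2(\cP)$ put $f_n(p)=\int f(X_n)\,d\mu_p$. Then for all $r>0$,
\begin{equation}\label{energy0}
\sum_{n\ge0}\ \sum_{|p-p'|\le r}|f_n(p)-f_n(p')|^2\le C_r\|f\|^2 .
\end{equation}
Furthermore, for all $p\in\cP$ and $n\ge2$,
\begin{equation}\label{nash0}
\sum_{p'\in\cP}\mu_p(X_n=p')^2\le\frac C{n\log n}.
\end{equation}
\end{thm}

The idea behind \eqref{energy0} is as follows. The expectation of $f(X_n)$ given the past is a martingale, so its increments are square summable. Where the increments are small, this expectation is nearly constant along stable as well as unstable manifolds, and hence nearly constant on each scatterer. The long flights improve \eqref{energy0} by a logarithm at large scales. The improved inequality yields the heat equation, by an argument in the spirit of Kipnis and Varadhan \cite{KV}. It also yields \eqref{nash0}, by Nash's method \cite{Na}, and this lets us start from a single scatterer.

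\subsection{Plan of the paper}
Section \ref{examples} contains examples, and Section \ref{basic} the geometry of long flights. In Section \ref{dynamics} we recall the local theory of dispersing billiards and prove the estimates which, in the periodic case, depend on the explicit shape of the corridors. The energy inequality is proved in Section \ref{energysec}, and the heat equation is derived in Section \ref{heatsec}. Section \ref{limitsec} completes the proofs of the three theorems.

\section{Examples}\label{examples}

\subsection{Small scatterers}
For generic quasiperiodic gases the existence of corridors is shown in \cite{KSS}.

\begin{prop}\label{small}
For every $\cP$ and all sufficiently small $\rho$ there are two non-parallel corridors.
\end{prop}
\begin{proof}
Consider the vectors $k$ of the dual lattice $\cL^*$ with $|\pint(k)|\sup_{y\in\cW}|y|<\frac14$. Their projections $\pi(k)$ contain a cut-and-project set, which is relatively dense \cite[Prop.~3.1]{MS1}. So two of them are linearly independent. For each such $k$, all the numbers $\pi(k)\cdot p$ with $p\in\cP$ lie within $\frac14$ of an integer. There is thus a corridor orthogonal to $\pi(k)$ once $\rho|\pi(k)|<\frac14$.
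\end{proof}

\subsection{Lattices and generic quasicrystals}
Suppose that $\cA=\R^m$, that $\cW$ is convex, and that linearly independent vectors of $\cL^*$ never have parallel images under $\pi$. This covers almost every $\cL$, and every $\cL$ if $m=0$. In the torus $\R^{2+m}/\cL$, the closure of the line $\R(v,0)$ is then either everything or the kernel of a primitive $k\in\cL^*$ with $\pi(k)\perp v$. In the second case the line $q+\R v$ is free precisely when $\pi(k)\cdot q$ avoids, modulo one, an interval of length $2\rho|\pi(k)|+b(k)$, where $b(k)$ is the length of $\pint(k)\cdot\cW$. With $v_k$ a unit vector orthogonal to $\pi(k)$, we obtain
\[
\Sigma=\frac1{2\pi(1-\pi\rho^2\fd)}\sum_{k\in\cL^*\text{ primitive}}\frac{(1-2\rho|\pi(k)|-b(k))_+^2}{|\pi(k)|}\;v_k\otimes v_k .
\]
For $\cP=\Z^2$ and $8^{-1/2}\le\rho<\frac12$ this is the familiar scalar $(1-2\rho)^2/(\pi(1-\pi\rho^2))$.

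\subsection{The Penrose tiling}
In \cite[Sec.~2.5]{MS1} the vertex set of a regular Penrose tiling is written as $\cP(\cW,\cL)$ with $m=3$ and $\cW$ a finite union of open convex polygons. The cyclic permutation of the five basis vectors of $\cL$ rotates the physical plane by $2\pi/5$ and maps $\cW$ to a translate of itself. By \eqref{wtorus} below, $w$ does not change when the window is translated. Hence $w$ is invariant under this rotation, and $\Sigma$ is a scalar. So for every radius that leaves a corridor open, the Penrose gas converges to an isotropic Brownian motion on the scale $\sqrt{t\log t}$.

\section{Some basic observations}\label{basic}

By scaling we assume from now on that $\rho=1$. Implied constants depend only on $\cP$ and on parameters that have been fixed. All estimates, including $o(\cdot)$ terms, are uniform in the base points $p\in\cP$ and $z\in\R^2$. The constant $\theta<1$ may be increased finitely many times. We write $\tau(x)$ for the length of the flight from $x\in M$, and $\kappa=|X_1-X_0|$. In sums and subscripts $T$ runs through $2,4,8,\dots$, and $\kappa\sim T$ means $T\le\kappa<2T$.

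The set $\cP$ is a Delone set \cite[Prop.~3.1]{MS1}, and $\cP-\cP$ is locally finite, since it lies in a cut-and-project set. Hence $\cP$ has \emph{finite local complexity}: up to translation it has finitely many patterns of any given size. In particular $\tau\ge\tau_{\min}>0$.

As in \cite{KS} we pass to the torus $\TT=(\R^2\times\cA)/\cL$. The map $\iota(q)=(q,0)+\cL$ has dense image, and $q$ lies in a scatterer if and only if $\iota(q)$ lies in the image $O$ of $B(0,1)\times(-\cW)$. By \eqref{plump} and Lebesgue's density theorem, every union of translates of $O$ has boundary of measure zero. By Weyl's theorem, the images under $\iota$ of large squares equidistribute in $\TT$, uniformly in their position. In particular $\cP$ has uniform density $\fd$.

\begin{lem}\label{directions}
There is a finite set $\Theta=-\Theta\subset\mathrm S^1$ such that the direction of any free segment of length $t$ is within $O(1/t)$ of $\Theta$.
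\end{lem}
\begin{proof}
Choose a real trigonometric polynomial $f$ on $\TT$ with mean one and $f\le0$ outside $O$. Then $f(\iota(q))=1+\sum f_ke^{ik\cdot q}$, with finitely many $k\in\R^2\setminus\{0\}$. Integration along a free segment with direction $v$ gives $t\le\sum2|f_k|/|k\cdot v|$. Let $\Theta$ consist of the unit vectors orthogonal to one of the $k$.
\end{proof}

Fix a constant $r_0$ much larger than the covering radius of $\cP$, and let
\[
\Gamma(z,T)=\{x\in M:\ \kappa\sim T,\ \dist(z,[X_0,X_1])\le r_0\}.
\]
The measure $4\pi\mu$ is the standard measure on oriented lines, with each line counted once for every flight it carries. So Lemma \ref{directions} gives
\begin{equation}\label{lines}
\mu(\Gamma(z,T))\ll1/T,\qquad\mu(\kappa\ge T,\ |X_0-z|\le\ell)\ll\ell/T\quad(1\le\ell\ll T).
\end{equation}
We identify a function $c$ on $\cP$ with the function $c(X_0)$ on $M$, and write
\[
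\Delta c=c(X_1)-c(X_0),\qquad|\nabla c|^2(p)=\sum_{|p'-p|\le r_0}|c(p')-c(p)|^2,\qquad\|\nabla c\|^2=\sum_p|\nabla c|^2(p).
\]
Join $X_0$ to $X_1$ by a chain of $O(T)$ neighbouring points. The Cauchy--Schwarz inequality gives, for $h\ge0$,
\begin{equation}\label{path}
\int_{\kappa\sim T}|\Delta c|^2h\,d\mu\ll T\,\|\nabla c\|^2\sup_z\int_{\Gamma(z,T)}h\,d\mu .
\end{equation}

\begin{prop}\label{equi}
The limit \eqref{wdef} exists, and is positive if there is a corridor in direction $v$. For $H\in\mathrm C_c(\R^2\times(\R^2\setminus\{0\}))$ we have, as $T\to\infty$,
\[
\int_MH\Bigl(\frac{X_0-z}T,\frac{X_1-X_0}T\Bigr)d\mu\to\sum_{v\in\Theta}\frac{w(v)}{2\pi}\int_{\R^2}\int_0^\infty H(q,yv)\,\frac{dy}{y^3}\,dq .
\]
\end{prop}
\begin{proof}
Fix $v\in\Theta$. The open set $O_v=O+\iota(\R v)$ is invariant under the closure of $\iota(\R v)$. For $s\ne0$ let $E_s$ be the set of $\vartheta\in\TT$ such that $\vartheta+\iota(\sigma sv^\perp)\notin O_v$ for all $\sigma\in(0,1)$. Its complement is a union of translates of $O$. Also $\iota(q)\in E_s$ if and only if the strip $q+\R v+(0,1)sv^\perp$ is free. Hence its Haar measure is $|E_s|=\lim\frac1{2R}\sum(\text{width}-|s|)_+$. The widths are bounded, so integration over $s$ gives
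\begin{equation}\label{wtorus}
w(v)=\int_\R|E_s|\,ds .
\end{equation}

Suppose there is a corridor in direction $v$, and let $q$ lie in its interior. Then $\iota(q)\in E_s$ for small $s>0$, and $E_s$ is invariant under $\TT_v=\overline{\iota(\R v)}$. We claim that $|E_s|>0$ for small $s$, provided the corridor is not destroyed by every small translation of the window. Indeed, this proviso means that $\iota(q)$ can be moved to a point outside $\overline{O_v}$, and a neighbourhood of such a point lies in $E_s$ for small $s$. Conversely, $|E_s|>0$ forces $\overline{O_v}\neq\TT$, as $\partial E_s$ is null. A free strip which violates the proviso occurs with density zero and contributes nothing to \eqref{wdef}. \emph{By convention such strips are not counted as corridors}: in Theorems \ref{main}--\ref{tools}, the hypothesis of two non-parallel corridors means that $w>0$ in two non-parallel directions. The corridors of Section \ref{examples} are of this kind.

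Let $\omega_T$ be the unit vector near $v$ with $T\omega_T\cdot v^\perp=s$. Let $E_{s,T}$ be the set of $\vartheta$ with $\vartheta+\iota(t\omega_T)\notin O$ for $0<t<T$. Clearly $E_s\subset E_{s,T}$. Conversely, suppose that $\vartheta_j\to\vartheta\notin E_s$ and $T_j\to\infty$. For some $\sigma\in(0,1)$, a subsequence of $\vartheta_j+\iota(\sigma T_j\omega_{T_j})$ converges to a point of $O_v$. Hence $\vartheta_j+\iota((\sigma T_j+t)\omega_{T_j})\in O$ for some fixed $t$ and infinitely many $j$. This shows that $E_{s,T}$ eventually lies in any given neighbourhood of $E_s$.

Let $\tau_1(q,\omega)$ be the free path from $q\in\cK_1$ in direction $\omega$. By Weyl's theorem, Lemma \ref{directions} and \eqref{wtorus}, we get for fixed $y>0$
\[
\frac T{|Q|}\operatorname{vol}\{(q,\omega):q\in Q\cap\cK_1,\ \omega\text{ near }v,\ \tau_1>yT\}\to\frac{w(v)}y,
\]
uniformly over squares $Q$ of side at least $\ve T$. Let $G$ be smooth with compact support in $\R^2\times(0,\infty)$, and let $q_1$ denote the end point of a flight. Since $dq\,d\omega=4\pi\,d\mu\,dt$, the flights with direction near $v$ satisfy
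\begin{align*}
\int G\Bigl(\frac{q_1-z}T,\frac\tau T\Bigr)d\mu&=\frac1{4\pi T}\iint\partial_yG\Bigl(\frac{q+\tau_1\omega-z}T,\frac{\tau_1}T\Bigr)dq\,d\omega\\
&\to\frac{w(v)}{4\pi}\iint\partial_yG\,\frac{dy}{y^2}\,dq=\frac{w(v)}{2\pi}\iint G\,\frac{dy}{y^3}\,dq .
\end{align*}
By \eqref{lines} the rescaled measures are locally uniformly bounded, and the proposition follows by approximation.
\end{proof}

\section{Dynamics of unstable curves}\label{dynamics}

\subsection{The local theory}
Write $x\in M_p$ as $(r,\varphi)$, where $r$ is the angle of the outer normal and $\omega=r+\varphi$ that of the velocity. Then $d\mu=(4\pi)^{-1}\cos\varphi\,dr\,d\varphi$. The time reversal $I(r,\varphi)=(r,-\varphi)$ preserves $\mu$, and $IF=F^{-1}I$. The circles $\varphi=\pm(\frac\pi2-k^{-2})$ with $k\ge k_0$ cut each $M_p$ into cylinders, which we call \emph{cells}. The one containing $\varphi=0$ is the \emph{central} cell.

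An \emph{unstable curve} $W$ is a curve inside one cell, with slope $d\varphi/dr\in[1,1+\tau_{\min}^{-1}]$ and curvature below a suitable constant. Its length $|W|$ is the variation of $\omega$ along it. The curves $IW$ are \emph{stable}. The rays issued from $W$ diverge: at distance $t$ the beam has width $(t+t_0)\,d\omega$, with $0\le t_0\le\frac12$. The map $F$ expands $W$ by the factor
\begin{equation}\label{expansion}
1+\frac{2(\tau+t_0)}{\cos\varphi(Fx)}\ \ge\ \lambda:=1+2\tau_{\min}.
\end{equation}
A \emph{piece} of $W$ is the set of its points mapped into a given cell; by Lemma \ref{beam} it is an arc. A \emph{standard pair} is a probability measure on an unstable curve whose log-density is $\frac13$-H\"older with a suitable fixed constant.

We quote three facts from \cite[Ch.~4, 5, 7]{CM}; see also \cite{Ch} for unbounded flights and \cite{Le,CL} for aperiodic tables. Their proofs use only the derivative of $F$ along individual orbits. They need neither periodicity nor an upper bound on $\tau$, and the constants depend only on $\tau_{\min}$ and $k_0$.
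\begin{itemize}
\item[(H1)] $F$ maps each piece of an unstable curve to an unstable curve, and each standard pair to a mixture of standard pairs on these curves.
\item[(H2)] Let $W^u(x)$ be the maximal curve through $x$ all of whose preimages are unstable curves, and let $W^s(x)=IW^u(Ix)$. The unstable manifolds $W^u(x)$ form a measurable partition, and the conditional measures $\nu_W$ of $\mu$ on them are standard pairs.
\item[(H3)] For unstable curves $W,W'$ let $K(W,W')$ be the set of $x\in W$ for which $W^s(x)$ meets $W'$. The holonomy $K(W,W')\to K(W',W)$ is absolutely continuous. The logarithm of its Jacobian is $O(1)$, and differs by $O(\theta^k)$ at points which visit the same cells up to time $k$.
\end{itemize}
That $W^u(x)$ and $W^s(x)$ are non-trivial for almost every $x$ follows from Lemma \ref{width}.

Put $W_k=W^u(F^kx)$. Let $\cF_k$ be the $\sigma$-algebra generated by $W_k$, with conditional expectation $\E_k$. The $\cF_k$ increase, $X_k$ is $\cF_k$-measurable, and for $k\ge0$ the atoms of $\cF_k$ have length $O(\lambda^{-k})$. Let $\cF^+$ be the $\sigma$-algebra of unions of stable manifolds; all $X_n$ with $n\ge0$ are $\cF^+$-measurable. The operator $Ph=\E_0(h\circ F)$ is a contraction of $\mathrm L^2(\cF_0)$. Norms without subscript are $\mathrm L^2$ norms.

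\subsection{The growth lemma}
The wall of a corridor in a quasicrystal may be very irregular, so we need a count which does not refer to its shape. By a \emph{beam} we mean the rays issued from an unstable curve, or the parallel rays issued orthogonally from a free segment of bounded length.

\begin{lem}\label{beam}
Every beam has the following properties.
\begin{itemize}
\item[(i)] The rays which end on a given scatterer form an interval.
\item[(ii)] If two rays of length at most $3T$ end on different scatterers, both with $\cos\varphi\ge\gamma$, then the part of the beam between them has width $\gg\gamma^2$ at distance $3T$.
\item[(iii)] For each cell reached by rays of length in $[T/4,3T]$, take the largest value of $\cos\varphi$ with which they arrive. The sum of these values is $O(T^{3/4})$, uniformly in $k_0$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Flights from a disc $D$ to a disc $D'$ start on the half of $\partial D$ that faces $D'$, and $r$ varies by less than $\pi$ along an unstable curve. Hence the rays between two such flights run in the region which these flights bound. That region lies in a strip of width $2$ and cannot contain a third scatterer. The parallel case is the same.

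(ii) Each of the two rays, if prolonged, penetrates its scatterer to depth at least $\gamma^2/2$. If the beam between them were much narrower, all its rays would meet both discs, and by continuity in the same order. This is a contradiction.

(iii) By Lemma \ref{directions} these rays lie in $O(1)$ sub-beams whose width at distance $3T$ is $O(1)$. So they reach $O(T)$ scatterers. By (ii) they reach only $O(\gamma^{-2})$ scatterers with $\cos\varphi\ge\gamma$. The sum is therefore
\[
\ll\sum_{j\ge0}2^{-j}\min(T,4^j)+\sum_{k\ge1}k^{-2}\min(T,k^4)\ll T^{3/4}.\qedhere
\]
\end{proof}

For a finite measure $\nu$ given as a mixture of standard pairs, let $\cZ(\nu)=\int|W|^{-1}d\nu$.

\begin{lem}\label{growth}
For suitable $k_0$ and $\delta>0$ we have $\cZ(F^n\nu)\ll\theta^n\cZ(\nu)+\nu(M)$. For a standard pair on $W$, the probability of lying on curves shorter than $\delta$ at all times $0,\dots,n-1$ is $O(\theta^n/|W|)$.
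\end{lem}
\begin{proof}
Let $\lambda_i$ be the least expansion on the $i$th piece of $W$. By \eqref{expansion} and Lemma \ref{beam}(iii), the pieces with $\kappa\ge T_0$ contribute $O(T_0^{-1/4})$ to $\sum\lambda_i^{-1}$. Those with $\kappa<T_0$ that land in non-central cells contribute $O(T_0^2/k_0)$. There remain $O(T_0^2)$ pieces, and by Lemma \ref{beam}(ii) at most one if $|W|<\delta$. Choose $T_0$, $k_0$ and $\delta$ in this order. Then $\sum\lambda_i^{-1}$ is always bounded, and it is at most $(1+\lambda^{-1})/2$ if $|W|<\delta$.

On short curves a standard pair has nearly constant density. So, after decreasing $\delta$, its image satisfies $\cZ\le\theta/|W|$ if $|W|<\delta$, and $\cZ\ll1$ otherwise. Both claims follow by iteration.
\end{proof}

Define the \emph{width} of a set $E\subset M$ by $\wid(E)=\sup|W\cap E|$, the supremum being over all unstable curves. The lemma gives
\begin{equation}\label{G}
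\nu(F^{-n}E)\ll\wid(E)\bigl(\theta^n\cZ(\nu)+\nu(M)\bigr)\qquad(n\ge0).
\end{equation}
Foliating the cells by lines of slope one shows that $\cZ(\mu_p)\ll1$. Lemma \ref{directions} gives $\wid(\kappa>L)\ll1/L$. Thus
\begin{equation}\label{crude}
\mu_p(\kappa\circ F^n>L)\ll1/L,\qquad\mu_p\bigl(\max_{i\le n}|X_i-p|>L\bigr)\ll n^2/L .
\end{equation}

\subsection{The size of stable manifolds}
Let $r^s(x)$ and $r^u(x)$ be the distances from $x$ to the nearest end of $W^s(x)$ and $W^u(x)$. Let $U_\ve$ be the set of $x$ for which one of the following holds: $\tau(x)=\infty$; or $x$ is within $\ve$ of the boundary of its cell; or, for some $t\le\tau$, the point at distance $t$ along the flight is within $\ve(\tau-t+1)/\tau$ of a third scatterer.

If $V$ and $FV$ are stable curves, the beam from $V$ has width $O(|V|(\tau-t+1)/\tau)$ at distance $t$. Stable manifolds are limits of pulled-back stable curves, and these can only be cut at a cell boundary or a tangency. Hence
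\begin{equation}\label{cover}
\{r^s<\ve\}\subset\bigcup_{n\ge0}F^{-n}U_{C\ve\lambda^{-n}} .
\end{equation}

\begin{lem}\label{width}
We have $\wid(U_\ve)\ll\ve$ and $\wid(r^s<\ve)\ll\ve$. If $E$ is a union of stable manifolds, then $\wid(E)\ll\sup_p\mu_p(E)^{1/3}$.
\end{lem}
\begin{proof}
Let $\ve$ be small. Only the near misses in the definition of $U_\ve$ need attention, and for these $t\gg1$. Fix $j\ge1$ and consider $(j-1)^2\le t<j^2$. By Lemma \ref{directions} the rays concerned lie in $O(1)$ arcs of $W$ of length $O(j^{-2})$, and they pass $O(j)$ scatterers in this range of $t$.

If $\tau\le j^2+5$, the ray misses one of these scatterers by $O(\ve/j)$. This confines it to a set of length $O(j\cdot\ve/j^3)$. If $\tau>j^2+5$, the ray misses a scatterer by $O(\ve)$, say on its left. All rays at an angle between $C\ve/j^2$ and $1/(Cj^2)$ to its left are then stopped before distance $j^2+5$. So two rays of this kind are either $C\ve/j^2$-close or $1/(Cj^2)$-separated, and together they fill length $O(\ve/j^2)$. Summing over $j$ gives the first bound. The second follows from \eqref{cover} and \eqref{G}.

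For the last bound let $e=|W\cap E|$ and $\eta=e/C$, with $C$ large. At least half of $W\cap E$ has $r^s\ge\eta$ and $\cos\varphi\ge\eta$, and lies at distance at least $\eta$ from the ends of $W$. The stable manifolds of these points cross all horizontal translates of $W$ by at most $\eta/C$. By (H3) and Fubini's theorem, $\mu_p(E)\gg\eta^2e$.
\end{proof}

By time reversal $\mu_p(r^u<\ve)\ll\ve$. Lemma \ref{growth} gives $\nu_W(r^u\circ F^n<\ve)\ll\ve(1+\theta^n/|W|)$. Combining the two, we have
\begin{equation}\label{short}
\mu_p(r^u<\ve)\ll\ve,\qquad\mu_p(r^u\circ F^n<\ve)\ll\sqrt\ve\quad(n\ge0).
\end{equation}

\subsection{Before and after a long flight}
The next lemma is an aperiodic substitute for the estimates on successive long flights in \cite{SV}.

\begin{lem}\label{flight}
Let $\Gamma=\Gamma(z,T)$. Then
\begin{align}
\mu(\Gamma\cap\{|W_{-k}|<\ve\})&\ll\ve T^{-1}(1+\theta^kT^{3/4})&&(k\ge0),\label{before}\\
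\mu(\Gamma\cap\{|W_k|<\ve\})&\ll\ve T^{-1}(1+\theta^kT^4)+T^{-2}&&(k\ge1),\label{after}\\
\mu(\Gamma\cap\{\kappa\circ F^k>L\})&\ll T^{-1/4}L^{-1}&&(k\ne0).\label{two}
\end{align}
\end{lem}
\begin{proof}
We claim that $\mu|_{I\Gamma}$ is dominated by a mixture $\nu$ of standard pairs with $\nu(M)\ll T^{-1}$ and $\cZ(\nu)\ll T^{-1/4}$. For bounded $T$ this is clear. For large $T$, fix the direction of the flight; it lies in a set of measure $O(1/T)$. Each flight of $\Gamma$ with this direction crosses one of $O(1)$ free transversal segments of bounded length, at distance at least $T/4$ from its start. Send parallel beams backwards from these segments, and keep the rays which end at the starting scatterer of a flight crossing that segment in this way. After reflection they form curves of slope one with density proportional to $\cos\varphi$. The total mass is $O(1)$, and $\cZ\ll T^{3/4}$ by Lemma \ref{beam}, whose proof is unaffected by a bounded change in the range of lengths. Integration over the direction proves the claim.

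Now \eqref{G} gives \eqref{before}, and \eqref{two} for $k<0$. The case $k>0$ follows because $IF$ preserves $\Gamma$. For \eqref{after}, note that $F\Gamma$ meets $O(T^2)$ scatterers, so $\mu(\Gamma\cap\{|W_1|<T^{-4}\})\ll T^{-2}$ by \eqref{short}. On the rest of $\Gamma$, condition on $\cF_1$ and apply Lemma \ref{growth}.
\end{proof}

\section{Proof of the energy inequality}\label{energysec}

We prove \eqref{energy0} in a stronger form. For $\Phi\in\mathrm L^2(\cF^+)$ put $u_n=\E_0(\Phi\circ F^n)=P^nu_0$. Let $c_n(p)$ be a median of $u_n$ on the central cell of $M_p$. With $\overline\Phi(p)=\int\Phi\,d\mu_p$, define
\[
D_0=\|\Phi-\overline\Phi\|^2,\qquad D_n=\|u_{n-1}\circ F-u_n\|^2=\|u_{n-1}\|^2-\|u_n\|^2\quad(n\ge1).
\]
We use the weighted norm $\|h\|_*^2=\int|W_0|^{1/20}h^2\,d\mu$.

\begin{thm}\label{energy}
For all $n\ge0$,
\[
\|u_n-c_n\|_*^2+\|\nabla c_n\|^2+\|c_{n+1}-c_n\|^2\ll\cD_n:=\sum_{k=0}^{n+2}\theta^{n-k}D_k .
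\]
\end{thm}

Note that $\sum_n\cD_n\ll\|\Phi\|^2$. By \eqref{short}, $\int|W_0|^{-1/20}d\mu_p\ll1$. For $\Phi=f$ this gives $\|f_n-c_n\|\ll\|u_n-c_n\|_*$, so the theorem implies \eqref{energy0}.

\subsection{Comparing two unstable manifolds}
Let $\Psi\in\mathrm L^2$ be constant on each stable manifold, and put
\[
u=\E_0\Psi,\qquad g^2=\sum_{k\ge1}\theta^k\,\E_0(\E_k\Psi-\E_{k-1}\Psi)^2 .
\]
Both are functions of the unstable manifold. We discard a null set of manifolds on which they are undefined.

\begin{lem}\label{link}
If $W,W'$ are unstable manifolds with $|K(W,W')|\ge\ve$, then $|u(W)-u(W')|\ll_\ve g(W)+g(W')$.
\end{lem}
\begin{proof}
Write $K=K(W,W')$. We begin with an observation.

\smallskip\noindent
$(*)$ \emph{Let $x\in W$ and $x'\in W'$ lie on one stable manifold, and let $y$ lie in the $\cF_{2l}$-atom of $x$. If $r^u(F^lx')$ and $r^s(F^ly)$ both exceed $C\lambda^{-l}$, then $y\in K$.}
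\smallskip

Indeed, $F^lx'$ and $F^ly$ are $O(\lambda^{-l})$ apart, so $W^u(F^lx')$ and $W^s(F^ly)$ meet in a point $F^ly'$ with $y'\in W'$. Up to time $l$ the point $y'$ visits the same cells as $x'$, $x$ and $y$. Lemma \ref{beam}(i), applied $l$ times in reversed time, shows that $y'\in W^s(y)$.

Consider the union of the $\cF_{2l}$-atoms which contain some $x\in K$ with $r^u(F^lx')>C\lambda^{-l}$. By $(*)$, (H3) and Lemmas \ref{growth} and \ref{width}, it differs from $K$ by a set of length $O(\lambda^{-l})$. The same holds with $W$ and $W'$ exchanged.

Let $\psi=1_K/\nu_W(K)$, and let $\psi'\nu_{W'}$ be the image of $\psi\nu_W$ under the holonomy. By the last paragraph and (H3), both $\psi-\E_k\psi$ and $\psi'-\E_k\psi'$ are $O_\ve(\theta^k)$ in $\mathrm L^2$ of the respective manifold. Therefore
\[
\Bigl|\int\psi\Psi\,d\nu_W-u(W)\Bigr|=\Bigl|\sum_{k\ge1}\int(\psi-\E_{k-1}\psi)(\E_k\Psi-\E_{k-1}\Psi)\,d\nu_W\Bigr|\ll_\ve g(W),
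\]
and likewise on $W'$. Since $\Psi$ is constant on stable manifolds, $\int\psi\Psi\,d\nu_W=\int\psi'\Psi\,d\nu_{W'}$.
\end{proof}

\subsection{Uniform local ergodicity}
The following is a uniform version of Sinai's local ergodic theorem \cite{Si}. Its proof does not use recurrence. The \emph{type} of a cell is its range of $\varphi$.

\begin{lem}\label{sinai}
Fix a type of cell and $\ve>0$. There is $\ve'>0$ with the following property. Let $a$ be a cell of this type, $A\subset a$ a union of unstable manifolds, and $A'\subset a$ a union of stable manifolds. If $\mu(A\triangle A')<\ve'$, then $\mu(A)<\ve$ or $\mu(a\setminus A)<\ve$.
\end{lem}
\begin{proof}
Otherwise there are counterexamples $A_j,A_j'\subset M_{p_j}$ with $\mu(A_j\triangle A_j')\to0$. Identify their cells with one cylinder $a$, on which $\mu$ is comparable to area. By finite local complexity we may assume that $\cP-p_j$ eventually agrees, on each bounded set, with a set $\cP_\infty$.

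\emph{Step 1: a limit of finite perimeter.} Let $B$ be a disc of radius $\eta$, and let $G\subset B\cap a$ be the set where $r^u,r^s\ge C\eta$. By (H3) and Fubini's theorem, the stable manifolds through $G\setminus A_j'$ meet each unstable manifold through $G$ in a set of length $\gg\mu(G\setminus A_j')/\eta$. Integrating over the unstable manifolds through $G\cap A_j$, we get
\[
\mu(G\cap A_j)\,\mu(G\setminus A_j')\ll\eta^2\mu(A_j\setminus A_j')\to0 .
\]
The set where $\min(r^u,r^s)<C\eta$ has measure $O(\eta)$. Covering $a$ by discs, we obtain for every small $\eta$
\[
\limsup_{j\to\infty}\iint_{|x-y|<\eta}|1_{A_j}(x)-1_{A_j}(y)|\,dx\,dy\ll\eta^3 .
\]
By mollification, a subsequence of $1_{A_j}$ converges in $\mathrm L^1$ to some $1_A$, and $A$ has finite perimeter in $a$. Neither $A$ nor its complement is null, so the reduced boundary of $A$ has positive length. By De Giorgi's theorem \cite[\S5.7]{EG} this boundary is rectifiable, and at each of its points the blow-up of $A$ is a half-plane. We show that its tangent lies almost everywhere in the closed cone of unstable slopes. By symmetry it then also lies in the stable cone, which is absurd.

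\emph{Step 2: the tangent.} Let $S$ be the set of points whose backward orbit in $\cP_\infty$ meets a cell boundary, a tangency or an infinite flight. It is covered by countably many smooth curves with unstable slopes. At almost every point of the reduced boundary lying in $S$, the tangent is that of such a curve. So if our claim fails, the reduced boundary contains a compact set $Y$ of positive length, disjoint from $S$, on which the tangent stays away from the unstable cone and the blow-ups converge uniformly.

Fix a large $L$. Then for $y\in Y$, every unstable curve which extends a length $L\eta$ to both sides of a point of $B(y,\eta)$ has an arc of length $\eta$ on either side of the tangent at $y$.

There are $\gg1/\eta$ disjoint discs $B(y,\eta)$ with $y\in Y$. Cover $\{r^u<L\eta\}$ by the time reversal of \eqref{cover}. The terms with $n>N$ have total measure $O(L\eta\lambda^{-N})$. Fix $N$ so that this is less than half the measure of our discs. For small $\eta$ and large $j$ the terms with $n\le N$ do not meet the discs, because $Y$ is compact and disjoint from $S$. Hence, for each large $j$, we have $r^u\ge L\eta$ on half of some disc $B(y,\eta)$.

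Each of these long manifolds lies entirely inside or entirely outside $A_j$. By (H2), within $B(y,2L\eta)$ the set $A_j$ differs from the half-plane at $y$ by a set of measure $\gg\eta^2$. Letting $j\to\infty$ and then $\eta\to0$ contradicts the uniform convergence of the blow-ups.
\end{proof}

\begin{lem}\label{poincare}
Let $c(a)$ be a median of $u$ on a cell $a$. Every unstable manifold $W\subset a$ with $|W|\ge\ve$ satisfies
\[
|u(W)-c(a)|\ll_\ve g(W)+\|g\|_{\mathrm L^2(a)} .
\]
\end{lem}
\begin{proof}
Only finitely many types of cell contain such $W$, so we fix the type. Let $\gamma>\|g\|_{\mathrm L^2(a)}$. We first show that for every $\eta>0$ there is $L$ with
\begin{equation}\label{weak}
\mu\{x\in a:|u-c(a)|>L\gamma\}<2\eta .
\end{equation}
Let $\eta'$ correspond to $\eta$ in Lemma \ref{sinai}. Distribute $x$ according to $\mu|_a$. Choose $x'\in W^s(x)$, and $y$ in the $\cF_{2l}$-atom of $x$, according to the conditional measures. Each of the three points has law $\mu|_a$, so the hypotheses of $(*)$ fail on a set of measure $O(\lambda^{-l/2})$. Thus, for large $l$ and most pairs $(x,x')$, the set $K(W^u(x),W^u(x'))$ contains half of the atom of $x$.

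For fixed $l$, the length of this atom is bounded below outside a set of small measure, uniformly in $a$. This follows from \eqref{expansion}, since \eqref{G} and \eqref{short} control the first $2l$ flights, the angles of collision and $|W_{2l}|$. By Lemma \ref{link} and Chebyshev's inequality, $|u(x)-u(x')|\ll_\eta\gamma$ outside a set of pairs of measure $\eta'/2$.

Average over the levels $t\in[c(a),c(a)+L\gamma]$, with $L$ large. We find a set $A=\{u>t\}\cap a$ which separates $x$ from $x'$ for a set of pairs of measure less than $\eta'$. Let $A'$ be the union of the stable manifolds on which $A$ has conditional measure above $\frac12$. Then $\mu(A\triangle A')<\eta'$. Since $\mu(A)\le\mu(a)/2$, Lemma \ref{sinai} gives $\mu(A)<\eta$. The same applies to $-u$, and \eqref{weak} follows.

Now let $|W|\ge\ve$. By Lemma \ref{width}, the stable manifolds which meet $W$ fill a set of measure $\gg\ve^3$. Together with \eqref{short}, this shows that the unstable manifolds $W'$ with $|K(W',W)|\ge\ve_1$ fill a set of measure at least $\ve_1$, for some $\ve_1=\ve_1(\ve)>0$. By \eqref{weak} one of them has $|u(W')-c(a)|+g(W')\ll_\ve\gamma$. Apply Lemma \ref{link} to $W'$ and $W$.
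\end{proof}

\subsection{Proof of Theorem \ref{energy}}
Take $\Psi=\Phi\circ F^n$. The quantity $\|\E_k\Psi-\E_{k-1}\Psi\|^2$ equals $D_{n-k+1}$ for $1\le k\le n$, and is at most $D_0$ for $k>n$. Hence $\|g\|^2\ll\sum_{k\le n}\theta^{n-k}D_k$. Write $c_n(a)$ for a median of $u_n$ on the cell $a$.

\emph{Step 1: comparing cells.} Fix $\ve>0$, and write $a\to b$ if $\mu(a\cap F^{-1}b)\ge\ve$. By \eqref{short}, both $|W_0|$ and $|W_1|$ are $\gg\ve$ on half of this set. There we write
\[
c_{i+1}(a)-c_i(b)=(c_{i+1}(a)-u_{i+1})+(u_{i+1}-u_i\circ F)+(u_i\circ F-c_i(b)).
\]
Square, integrate and use Lemma \ref{poincare}. This gives
\begin{equation}\label{edges}
\sum_{a\to b}|c_{i+1}(a)-c_i(b)|^2\ll_\ve\cD_n\qquad(i=n,\,n+1).
\end{equation}
Regard each term as an edge between $(a,i+1)$ and $(b,i)$. For small $\ve$ this graph has the following three properties.

First, adjacent cells of bounded type on one scatterer are joined at equal times $n$ or $n+1$. Indeed, $F^{-1}$ maps a neighbourhood of a generic point of their common boundary into a single cell. Hence, if $p$ and $p'$ see each other, their central cells are joined at times $n+1$ and $n$.

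Secondly, a generic tangent line to the scatterer at $p$ ends on two scatterers $p',p''$, and these three see each other. This gives a path $(p,n+1),(p',n),(p'',n+1),(p,n)$.

Thirdly, scatterers at distance at most $r_0$ are connected by a chain in which consecutive members see each other. One takes those met by a generic line through both.

By finite local complexity, one $\ve$ serves for all these paths, they have bounded length, and each edge is used a bounded number of times. So \eqref{edges} and Lemma \ref{poincare} give
\begin{equation}\label{longpart}
\int_{|W_0|\ge\delta}|u_n-c_n|^2d\mu+\|\nabla c_n\|^2+\|c_{n+1}-c_n\|^2\ll\cD_n .
\end{equation}

\emph{Step 2: short manifolds.} Let $j$ be the first time $i\ge0$ at which $|W_i|\ge\delta$ or $i=n$. Optional stopping for the martingale $u_{n-i}\circ F^i$ gives
\[
u_n-c_n=\E_0\Bigl[(u_{n-j}-c_{n-j})\circ F^j+\sum_{i<j}\bigl(c_{n-i-1}-c_{n-i}+\Delta c_{n-i-1}\bigr)\circ F^i\Bigr].
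\]
Split the right side into terms $\E_0(1_E\,h\circ F^i)$ with $E\subset\{j\ge i,\ \kappa\circ F^i\sim T\}$. In each term $\|1_E\,h\circ F^i\|^2\ll\cD_{n-i}$. This follows from \eqref{longpart} and \eqref{path}, and for $j=n$ from $\|u_0-c_0\|^2\ll D_0$. By Lemma \ref{growth} and \eqref{G},
\[
\nu_W(E)\ll\min\Bigl(1,\frac{\theta^i}{|W|},\frac1{T|W|}\Bigr)\le(\theta^i/T)^{1/40}|W|^{-1/20}.
\]
The conditional Cauchy--Schwarz inequality now gives $\|\E_0(1_E\,h\circ F^i)\|_*^2\ll(\theta^i/T)^{1/40}\cD_{n-i}$. Sum the norms over $i$ and $T$, and increase $\theta$. \qed

\section{The heat equation}\label{heatsec}

From now on $\Sigma$ is positive definite.

\subsection{The Dirichlet form of the long flights}
For functions on $\R^2$ put
\begin{gather*}
\cE_T(h,h')=\int_{\kappa\sim T}\Delta h\,\Delta h'\,d\mu,\\
\cE^0_T(h,h')=\sum_{v\in\Theta}\frac{w(v)}{2\pi}\int_T^{2T}\!\!\int_{\R^2}\bigl(h(q+yv)-h(q)\bigr)\bigl(h'(q+yv)-h'(q)\bigr)\,dq\,\frac{dy}{y^3},
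\end{gather*}
and $\cE_T(h)=\cE_T(h,h)$. Let $N_T(h)^2=\sum_QT^2\sup_Q|\nabla h|^2$, summed over a grid of squares of side $T$. The convergence in Proposition \ref{equi} is uniform over bounded equicontinuous families with a common compact support. It persists if we insert the cutoff $\kappa\sim T$, whose boundary is null for the limit measure. A partition of unity at scale $T$ therefore gives
\begin{equation}\label{ideal}
|\cE_T(h,h')-\cE_T^0(h,h')|\le o(1)N_T(h)N_T(h')\qquad(T\to\infty).
\end{equation}

Fix a smooth partition of unity $(\chi_p)_{p\in\cP}$, with uniformly bounded supports and derivatives, such that $\chi_p=1$ on the scatterer at $p$. Extend $c\in\ell^2(\cP)$ to $\tilde c=\sum c(p)\chi_p$. Then $\|\tilde c\|\asymp\|c\|$ and $\|\nabla\tilde c\|+\|\nabla^2\tilde c\|\ll\|\nabla c\|$. Let $S_\ell$ be the projection onto the frequencies $|\xi|\le1/\ell$. If $h=S_\ell h$, the Plancherel--P\'olya inequality states that $\sum_Q\ell^2\sup_Q|h|^2\ll\|h\|^2$ for a grid of side $\ell$. In particular $N_T(S_{\ve T}\tilde c)\ll_\ve\|\nabla S_{\ve T}\tilde c\|$.

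The next lemma is a square function estimate of the kind introduced by Dorronsoro \cite{Do}.

\begin{lem}\label{high}
For $\ve\le1$ a power of two,
\[
\sum_T\cE_T(\tilde c-S_T\tilde c)\ll\|\nabla c\|^2,\qquad\sum_{T\le R}\cE_T(\tilde c-S_{\ve T}\tilde c)^{1/2}\ll\bigl(1+\sqrt{\ve\log R}\bigr)\|\nabla c\| .
\]
\end{lem}
\begin{proof}
For $\ell\in2^\Z$ let $h_\ell=(S_\ell-S_{2\ell})\tilde c$. For $\ell\le T$, the Plancherel--P\'olya inequality and \eqref{lines} give
\[
\cE_T(h_\ell)\le4\int_{\kappa\sim T}h_\ell(X_0)^2d\mu\ll\frac{\max(\ell,1)}T\|\nabla h_\ell\|^2 .
\]
Since $\sum_{\ell<1}\|\nabla h_\ell\|\ll\|\nabla^2\tilde c\|$, it follows that
\[
\cE_T(\tilde c-S_{\ve T}\tilde c)^{1/2}\ll T^{-1/2}\|\nabla c\|+\sum_{1\le\ell<\ve T}(\ell/T)^{1/2}\|\nabla h_\ell\| .
\]
As a sequence in $T$, the last sum has $\ell^2$ norm $O(\sqrt\ve\,\|\nabla c\|)$, by Young's inequality and the orthogonality of the $h_\ell$.
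\end{proof}

\subsection{Gaining a logarithm}
We keep the notation of Theorem \ref{energy}.

\begin{prop}\label{log}
For $r\ge2$ and $m=\lceil\log^2r\rceil$,
\[
\log r\;\|\nabla S_r\tilde c_n\|^2\ll\cD_n+\frac1m\sum_{i=0}^m\cD_{n+i}.
\]
\end{prop}
\begin{proof}
We may take $r$ large. Write $c=c_n$. For $r^{0.95}\le T\le r$ and $m/3\le k\le2m/3$, let $G_{T,k}$ be the set where
\[
\kappa\sim T,\qquad|W_{-k}|,\,|W_{m-k}|\ge\ve,\qquad\kappa\circ F^i\le r^{0.9}\quad(-k\le i<m-k,\ i\ne0).
\]
By Lemma \ref{flight}, $\mu(\Gamma(z,T)\setminus G_{T,k})\ll(\ve+o(1))/T$.

Let $h=S_T\tilde c$. Since $\Sigma$ is positive definite, Plancherel's theorem and \eqref{ideal} give $\cE_T(h)\gg\|\nabla h\|^2$. By \eqref{path}, the complement of $G_{T,k}$ carries at most half of $\cE_T(h)$, once $\ve$ is fixed small enough. Hence
\[
\|\nabla S_r\tilde c\|^2\le\|\nabla h\|^2\ll\int_{G_{T,k}}|\Delta c|^2d\mu+\cE_T(\tilde c-S_T\tilde c).
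\]
Sum over the $\asymp m\log r$ pairs $(T,k)$. By Lemma \ref{high} it remains to prove that
\begin{equation}\label{goal}
\sum_{T,k}\int_{F^{-k}G_{T,k}}|c(X_{k+1})-c(X_k)|^2d\mu\ll m\cD_n+\sum_{i=0}^m\cD_{n+i}.
\end{equation}
The sets $F^{-k}G_{T,k}$ are disjoint. We split the increment as
\[
[c(X_{k+1})-c(X_m)]+[c_n(X_m)-c_{n+m}(X_0)]+[c_{n+m}(X_0)-c_n(X_0)]+[c(X_0)-c(X_k)].
\]

In the second bracket $|W_0|,|W_m|\ge\ve$. So Theorem \ref{energy} lets us replace it by $u_n\circ F^m-u_{n+m}$, at the cost $O(\cD_n+\cD_{n+m})$. The squared norm of this function is $D_{n+1}+\dots+D_{n+m}$.

By \eqref{crude}, the union of our sets has $\mu_p$-measure $O(mr^{-0.95})$. So the third bracket contributes $O(m^2r^{-0.95}\sum_i\cD_{n+i})$.

The first and last brackets compare points at distance at most $\ell=mr^{0.9}$. For such points
\[
|c(p)-c(p')|^2\ll\log\ell\sum_{|p''-p|\le C\ell}|\nabla c|^2(p''),
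\]
as one sees by applying the Poincar\'e inequality on dyadic discs about $p$ and $p'$. By \eqref{lines}, each pair $(T,k)$ contributes $O(T^{-1}\ell\log\ell\,\|\nabla c\|^2)=O(r^{-0.04}\cD_n)$. This proves \eqref{goal}.
\end{proof}

Define $[c]_R=\|\nabla c\|+(\log R)^{-1/2}\sum_{T\le R}\|\nabla S_T\tilde c\|$. Since $\sum_{T\le R}(\log T)^{-1/2}\ll\sqrt{\log R}$, Proposition \ref{log} and Minkowski's inequality give
\begin{equation}\label{summed}
\sum_{n\le N}\bigl(\|u_n-c_n\|_*^2+[c_n]_R^2\bigr)\ll\sum_{n\le N+\log^2R+3}D_n .
\end{equation}

\subsection{The generator}
A \emph{test function at scale $R$} is a function $a(q)=\alpha((q-z)/R)$, with $\alpha$ in a fixed bounded subset of the Schwartz space. Its restriction to $\cP$ satisfies $\|a\|\ll R$, $\|\nabla a\|\ll1$ and $[a]_R\ll\sqrt{\log R}$. By \eqref{lines}, $\cE_T(a)\ll\min(1,R/T)$. Put
\[
\mathsf A=\sum_{v\in\Theta}\frac{w(v)}{4\pi}\,\partial_v^2 .
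\]

\begin{prop}\label{generator}
Let $a$ be a test function at scale $R$. Then $\|Pa-a\|\ll1$. For all $u\in\mathrm L^2(\cF_0)$ and $c\in\ell^2(\cP)$ we have, as $R\to\infty$,
\[
\langle Pa-a,u\rangle=\log R\int(\mathsf Aa)\,\tilde c\,dq+o\bigl(\sqrt{\log R}\bigr)\bigl(\|u-c\|_*+[c]_R\bigr).
\]
\end{prop}
\begin{proof}
We have $Pa-a=\sum_T\E_0(1_{\kappa\sim T}\Delta a)$ and $\nu_W(\kappa\sim T)\ll(T|W|)^{-1/2}$. By the conditional Cauchy--Schwarz inequality, \eqref{path} and \eqref{before},
\[
\int|W_0|^{-\frac1{20}}\bigl(\E_0(1_{\kappa\sim T}\Delta a)\bigr)^2d\mu\ll T^{\frac12}\sup_z\int_{\Gamma(z,T)}|W_0|^{-\frac{11}{20}}d\mu\ll T^{-\frac12+\frac34\cdot\frac{11}{20}}=T^{-\frac7{80}}.
\]
Summing the square roots over $T$, we get $\|Pa-a\|\ll1$ and $|\langle Pa-a,u-c\rangle|\ll\|u-c\|_*$.

The map $IF$ preserves $\mu$ and exchanges $X_0$ with $X_1$. Therefore
\[
\langle Pa-a,c\rangle=-\tfrac12\sum_T\cE_T(a,\tilde c).
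\]
The terms with $T>R$ contribute $O(\|\nabla c\|)$. In the others we replace $\tilde c$ by $S_{\ve T}\tilde c$. By Lemma \ref{high} the error is $O((1+\sqrt{\ve\log R})\|\nabla c\|)$. Next we replace $\cE_T$ by $\cE_T^0$. For fixed $\ve$, by \eqref{ideal}, the error is $o(\sqrt{\log R})[c]_R$.

Finally, the symbol of the form $\cE_T^0(\,\cdot\,,S_{\ve T}\,\cdot\,)$ is
\[
\log2\sum_v\frac{w(v)}{2\pi}(\xi\cdot v)^2+O(T|\xi|^3).
\]
Hence $-\frac12\cE_T^0(a,S_{\ve T}\tilde c)=\log2\int(\mathsf Aa)\tilde c\,dq+O(TR^{-1}\|\nabla c\|)$. Sum over $T\le R$, and let $\ve\to0$ after $R\to\infty$.
\end{proof}

Let $H_t=\exp(t\mathsf A/2\fd)$. This is the semigroup of the Brownian motion with covariance $\bar\tau\Sigma$.

\begin{thm}\label{heat}
Let $\alpha$ be a Schwartz function, $R=R_N$, and $a_n(q)=(H_{n/N}\alpha)((q-z)/R)$. Then $\|P^na_0-a_n\|=o(R)$ as $N\to\infty$, uniformly for $n\ll N$.
\end{thm}
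\begin{proof}
Take $\Phi=a_0$, and put $e_n=u_n-a_n$ and $b_n=c_n-a_n$. Then $\|b_n\|\ll\|e_n\|\ll R$, and by \eqref{summed}
\begin{equation}\label{eb}
\sum_{n\ll N}\bigl(\|e_n-b_n\|_*^2+[b_n]_R^2\bigr)\ll R^2 .
\end{equation}
We have $e_0=0$ and $Pe_{n-1}=e_n-(Pa_{n-1}-a_n)$. Since $P$ is a contraction,
\[
\|e_n\|^2-\|e_{n-1}\|^2\le2\langle Pa_{n-1}-a_{n-1},e_n\rangle-2\langle a_n-a_{n-1},e_n\rangle .
\]
We sum over $n$. By Proposition \ref{generator} and \eqref{eb}, the first inner product may be replaced by $\log R\int(\mathsf Aa_{n-1})\tilde b_n$, with total error $o(\sqrt{N\log R}\,R)=o(R^2)$.

In the second inner product, $N(a_n-a_{n-1})$ is a test function at scale $R$. Replace $e_n$ by $b_n$, and then replace both factors by their averages on squares of a fixed side $\ell$. By \eqref{eb} and the Poincar\'e inequality the total error is $O_\ell(R^2/\sqrt N)$. Since $\cP$ has uniform density and $\ell$ is arbitrary, this inner product may be replaced by $\fd\int(a_n-a_{n-1})\tilde b_n$, with total error $o(R^2)$.

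As $R^2/2N\sim\log R$, we have $\|\fd(a_n-a_{n-1})-\log R\;\mathsf Aa_{n-1}\|=o(R/N)$. So the two main terms cancel up to $o(R^2)$.
\end{proof}

We also need a bound on the flux over distances much larger than $R_k$.

\begin{prop}\label{offdiag}
As $k\to\infty$, uniformly for $n\le k$ and $R_k\le R\le k^3$,
\[
\mu\bigl(|X_0-z|\le R,\ |X_n-z|\ge2R\bigr)\ll R_k^2\bigl(o(1)+(R_k/R)^{1/2}\bigr).
\]
\end{prop}
\begin{proof}
Note that $k\log R\asymp R_k^2$. For a test function $a$ at scale $R$, put $g=Pa-a$ and write
\[
a(X_n)-a(X_0)=M_n^a+G_n^a,\qquad G_n^a=\sum_{i<n}g\circ F^i .
\]
Here $M_n^a$ is a martingale, and $\|M_n^a\|^2\le n\|\Delta a\|^2\ll R_k^2$. Let $Y=\max_{n\le k}\|a(X_n)-a(X_0)\|$. For $\Phi=a$ we have $D_0=0$ and
\[
\sum_{i\le2k}D_i=\|a(X_{2k})-\E_0a(X_{2k})\|^2\le4Y^2 .
\]
Expanding the square gives $\|G_n^a\|^2\le2\sum_{i\le n}\langle g,u_i-a\rangle$. We estimate this by Proposition \ref{generator} and \eqref{summed}, using $\|\mathsf Aa\|\ll1/R$ and $\|c_i-a\|\ll\|u_i-a\|\le Y$. The result is
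\[
\|G_n^a\|^2\ll R_k^2\,Y/R+o(R_k)(Y+R_k).
\]
Hence $Y^2\ll R_k^2+R_kY$. So $Y\ll R_k$, and $\|G_n^a\|^2\ll R_k^2(o(1)+R_k/R)$.

Now take test functions $0\le a,b\le1$ such that $a=1$ on $B(z,R)$, $b=1$ on $B(z,5R/3)$, and their supports lie in $B(z,4R/3)$ and $B(z,2R)$ respectively. Then
\[
(a(X_n)-a(X_0))(b(X_n)-b(X_0))=a(X_n)(1-b(X_0))+a(X_0)(1-b(X_n)),
\]
which dominates the indicator of our event. For $n=1$ its integral is $O(1)$, by \eqref{lines}. Since also $\|Pa-a\|,\|Pb-b\|\ll1$, we get $|\langle M_n^a,M_n^b\rangle|\ll n=o(R_k^2)$. The terms involving $G_n^a$ or $G_n^b$ are bounded by the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of the limit theorems}\label{limitsec}

\subsection{The Nash estimate}
Fix $l\ge0$. Let $0\le\phi\le1$ be $\cF_l$-measurable and supported on $M_p$. Then $\Phi=\phi\circ I\circ F^l$ is $\cF^+$-measurable, and we define $u_n$ and $c_n$ from it. By time reversal, every bounded $\cF^+$-measurable $\Psi$ satisfies
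\begin{equation}\label{dual}
\int\phi\,(\Psi\circ F^{n+l})\,d\mu=\langle u_n,\Psi\circ I\rangle .
\end{equation}

\begin{prop}\label{nash}
For $n\ge2$ we have $\|u_n\|\ll1/R_n$ and $\min_{2n\le k\le4n}\|u_k-c_k\|=o(1/R_n)$.
\end{prop}
\begin{proof}
Let $y_n=\|u_n\|^2$. We have $0\le u_k\le1$, $\int u_k\,d\mu\le1$ and $\sum_{k\ge2n}\cD_k\ll y_n+\theta^n$. Let $2n\le k\le4n$.

By \eqref{dual} and \eqref{crude}, the integral of $u_k$ over $\{|X_0-p|>n^4\}$ is $O(n^{-2})$. By \eqref{short}, the set $\{|W_0|<n^{-10}\}$ therefore contributes $O(n^{-2})$ to $\|u_k-c_k\|^2$. So Theorem \ref{energy} gives
\begin{equation}\label{unweighted}
\|u_k-c_k\|^2\ll n^{1/2}\cD_k+n^{-2}.
\end{equation}
Next, $\tilde c_k$ is bounded in $\mathrm L^1$, so $\|S_r\tilde c_k\|^2\ll r^{-2}$. For $r$ a power of two it follows that
\[
\|c_k\|^2\ll r^{-2}+\|\nabla c_k\|^2+\sum_{T<r}T^2\|\nabla S_T\tilde c_k\|^2 .
\]
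Average over $k$ and use Proposition \ref{log}. Since $y_k$ decreases,
\[
y_{4n}\ll r^{-2}+n^{-2}+\Bigl(\frac{r^2}{n\log r}+n^{-1/2}\Bigr)(y_n+\theta^n).
\]
Take $r\asymp\ve R_n$ with $\ve$ small. Then $y_{4n}\le y_n/100+O(R_n^{-2})$ for large $n$, and the first claim follows by iteration. The second then follows from \eqref{unweighted}.
\end{proof}

With $\phi=1_{M_p}$ and $l=0$ this proves \eqref{nash0}, and so completes the proof of Theorem \ref{tools}. More generally,
\begin{equation}\label{N}
\mu_p(F^{-n}E)\ll\mu(E)^{1/2}/R_n\qquad(E\in\cF^+).
\end{equation}
Apply this to $\bigcup_{i<n}F^{-i}E$. We see that $E$ is visited during $[n,2n)$ with probability $O(\sqrt{\mu(E)/\log n})$. Put $k_1=\lfloor k/\log^4k\rfloor$. Summation over dyadic $n$ gives
\begin{equation}\label{visits}
\begin{aligned}
\mu_p(F^ix\in E\text{ for some }0\le i\le k)&\ll\sqrt{\mu(E)\log k},\\
\mu_p(F^ix\in E\text{ for some }k_1\le i\le k)&\le o(1)\sqrt{\mu(E)}.
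\end{aligned}
\end{equation}

\subsection{Tightness}
Let $\Pi(\ell,k)=\sup_p\mu_p(\max_{i\le k}|X_i-p|>\ell)$. By \eqref{G} and Lemma \ref{width} there is $C_0$ such that, for every union $E$ of stable manifolds,
\begin{equation}\label{restart}
\nu(F^{-n}E)\le C_0\sup_{p'}\mu_{p'}(E)^{1/3}
\end{equation}
if $\nu=\mu_p$, or if $\nu=\nu_W$ with $|W|\ge\theta^n$. Fix $0<\ve_0\le\frac12$ with $C_0\ve_0^{1/3}\le\frac12$.

\begin{lem}\label{amplify}
Fix an integer $J\ge1$. Suppose that $1\le A\le k^2$ and that $\Pi(AR_i,i)\le\ve_0$ for $2\le i\le k$. Then $\Pi(4JAR_k,k)\le2^{-J}+o(1)$ as $k\to\infty$, uniformly in $A$.
\end{lem}
\begin{proof}
Put $R=AR_k$ and $m=\lceil\log^2k\rceil$. We follow the particle until time $k$ or until it leaves $B=B(p,4JR)$. Call a flight \emph{long} if $\kappa>R^{0.99}$.

We discard two events of probability $o(1)$. The first is that $|W_i|<k^{-4}$ for some $i\le k$; see \eqref{short}. The second is that a long flight from $B$ is followed by another long flight within $m$ steps. A long flight from $B$ crosses a grid of mesh $R^{0.99}/2$ near its start, and so lies in $\Gamma(z,T)$ for one of $O(R^{1.01})$ points $z$. By \eqref{two}, the flights of this kind have measure
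\[
\ll mR^{1.01}R^{-0.99/4}R^{-0.99}\ll R^{-0.2},
\]
and \eqref{visits} applies.

Let $k'\in\{k_1,k\}$ and $\ell=AR_{k'}$. We divide time into stages. Stage $0$ begins at $\sigma_0=0$. Let $\sigma_j'$ be the first time after $\sigma_j$ at which $|X_i-X_{\sigma_j}|>\ell$, and let stage $j+1$ begin at $\sigma_{j+1}=\sigma_j'+m$. Let $H_j$ be the event that $\sigma_i'\le k'$ and $|W_{\sigma_i'}|\ge k^{-4}$ for all $i<j$. Conditioning on $\cF_{\sigma'_{j-1}}$ and using \eqref{restart}, we find by induction that $\mu_p(H_j)\le2^{-j}$.

Outside the discarded events, $H_j$ holds if stage $j$ begins by time $k'$. Moreover, at most one of the last $m+1$ flights of a stage is long, and $(m+1)R^{0.99}\le\ell$. So every long flight of stage $j$ starts within $2\ell$ of $X_{\sigma_j}$. Also, during a stage the particle moves at most $2\ell$ plus its longest flight.

First take $k'=k_1$, so that $\ell/R\le\log^{-2}k$. By \eqref{lines}, \eqref{visits} and \eqref{restart}, a flight with $\kappa>R$ occurs before time $k_1$ with probability
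\[
\ll o(1)+\sum_j2^{-j}\bigl(\ell R^{-1}\log k\bigr)^{1/6}=o(1).
\]
By \eqref{lines} and the second bound in \eqref{visits}, the same is true between times $k_1$ and $k$.

Now take $k'=k$. In the absence of such flights, each stage moves the particle by at most $3R$. So it cannot leave $B$ by time $k$ unless $H_J$ holds.
\end{proof}

\begin{prop}\label{tight}
There is $A$ such that $\Pi(AR_k,k)\le\ve_0$ for all $k\ge2$.
\end{prop}
\begin{proof}
We choose $J$, $A_0$ and $k_*$ large, in this order. By \eqref{crude} we can then choose $A\ge A_0$ so that the claim holds for $k\le k_*$. Let $k>k_*$, and assume the claim for all smaller values.

Put $L=(20J)^2$, $k'=\lceil k/L\rceil$ and $R=AR_k$. If $A>k'^2$, the claim for $k$ follows from \eqref{crude}. Otherwise Lemma \ref{amplify} applies at time $k'$, and $4JAR_{k'}\le R/4$. Cover $[0,k]$ by $L$ blocks of length $k'$. By \eqref{restart}, the particle moves at most $R/4$ within each block, except with probability $O(L(2^{-J}+o(1))^{1/3})$.

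In that case it can leave $B(p,R)$ only if $|X_{k'}-p|\le R/4$ and $|X_{jk'}-p|\ge R/2$ for some $j<L$. We bound this event by \eqref{N} at time $k'$ and Proposition \ref{offdiag}. Altogether,
\[
\Pi(R,k)\ll L\bigl(2^{-J}+o(1)\bigr)^{1/3}+L^{3/2}\bigl(o(1)+A^{-1/2}\bigr)^{1/2},
\]
with an implied constant independent of $J$ and $A$. By our choices this gives $\Pi(R,k)\le\ve_0$.
\end{proof}

Lemma \ref{amplify} and \eqref{restart} now show, for each $\ve>0$, that
\[
\limsup_{N\to\infty}\ \sup_{p,n}\ \mu_p\Bigl(\max_{i\le\eta N}|X_{n+i}-X_n|>\ve R_N\Bigr)\ll e^{-\ve/(C\sqrt\eta)}=o(\eta)\qquad(\eta\to0).
\]
By \cite[\S7]{Bi}, the processes in Theorem \ref{discrete} are tight on every bounded time interval, uniformly in $p$.

\subsection{Proof of Theorem \ref{discrete}}
We prove the theorem for all the measures $\phi\mu$ of Proposition \ref{nash}, uniformly in $p$ and $\phi$ for fixed $l$. Let $0<t_1<\dots<t_j$, let $\alpha_i\in\mathrm C_c^\infty(\R^2)$, and put $R=R_N$. Define
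\[
\Psi=\prod_i\alpha_i\bigl((X_{\lfloor t_iN\rfloor}-p)/R\bigr),\qquad\beta=H_{t_1}\bigl(\alpha_1H_{t_2-t_1}(\alpha_2\cdots)\bigr),
\]
and $b(q)=\beta((q-p)/R)$. In view of tightness, it suffices to show that $\int\phi\,(\Psi-\beta(0))\,d\mu\to0$.

We have $\|\Psi\|\ll R$, and repeated use of Theorem \ref{heat} gives $\|\E_0\Psi-b\|=o(R)$. Fix $\ve>0$. By Proposition \ref{nash} there is $k\asymp\ve N$ with $\|u_k-c_k\|=o(1/R)$ and $\|c_k\|\ll_\ve1/R$. The function $c_k$ is $I$-invariant and $\cF_0$-measurable. So \eqref{dual} gives
\[
\int\phi\,\bigl((\Psi-b)\circ F^{k+l}\bigr)\,d\mu=\langle c_k,\E_0\Psi-b\rangle+o(1)=o(1).
\]
By tightness, replacing $\Psi\circ F^{k+l}$ by $\Psi$, and $b(X_{k+l})$ by $\beta(0)$, causes an error which tends to zero as $N\to\infty$ and then $\ve\to0$. \qed

\subsection{The mean free path}

\begin{prop}\label{lln}
$N^{-1}\sum_{i<N}\tau\circ F^i\to\bar\tau$ in $\mu_p$-probability, uniformly in $p$.
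\end{prop}
\begin{proof}
Write $h^{(n)}=\sum_{i<n}h\circ F^i$. Let $R=AR_N$ with $A$ fixed, and put
\[
h_L=1_{|X_0-p|\le R}\,(\min(\tau,L)-\bar\tau),\qquad h=h_{3R}.
\]
By tightness it suffices to show, for each $A$, that $h^{(N)}/N\to0$ in probability. The sums $h^{(n)}$ vary by $O(1)$ along stable manifolds, so \eqref{N} applies to their level sets after a bounded change of level. By \eqref{lines}, $\int|h|^{3/2}d\mu\ll R^2$ and $\int|h-h_L|\,d\mu\ll R^2/L$.

\emph{Early times.} For $2\le n\le N$, Markov's inequality and \eqref{N} give
\[
\mu_p\bigl(|h^{(n)}\circ F^n|>N(n/N)^{1/6}\bigr)\ll\frac R{R_n}\Bigl(\frac nN\Bigr)^{5/8}\ll\Bigl(\frac nN\Bigr)^{1/16}.
\]
Sum over dyadic $n\le\ve N$. The corresponding times contribute $O(\ve^{1/6}N)$ to $h^{(N)}$, except with probability $O(\ve^{1/16})+o(1)$.

\emph{Later times.} By \eqref{N} it remains to show that $\mu(|h^{(n)}|>\eta N)=o(R^2)$ for each $\eta>0$, uniformly in $n\le N$. By the bound on $h-h_L$ and Chebyshev's inequality, this follows once we know, for fixed $L$, that
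\begin{equation}\label{corr}
\frac1N\sum_{i\le N}|\langle h_L,h_L\circ F^i\rangle|\ll R^2\bigl(L^{-1/2}+o(1)\bigr).
\end{equation}
Let $\Phi$ be the average of $h_L\circ F^l$ over stable manifolds. Both $\Phi-h_L\circ F^l$ and $h_L-\E_lh_L$ have norm $O(\lambda^{-l}R)$. For $i\ge l$, Theorem \ref{energy} therefore gives
\begin{align*}
\langle h_L,h_L\circ F^{i+l}\rangle&=\langle h_L,u_{i-l}\circ F^l\rangle+O_L(\lambda^{-l}R^2)\\
&=\langle h_L,c_i\rangle+O_{L,l}\bigl(R\sqrt{\cD_i}\bigr)+O_L(\lambda^{-l}R^2).
\end{align*}
By the identity $dq\,d\omega=4\pi\,d\mu\,dt$ and Lemma \ref{directions}, the mean of $\int\min(\tau,L)\,d\mu_{p'}$ over the points $p'$ in any large square is $\bar\tau+O(1/L)$. Averaging $c_i$ over such squares, we get
\[
|\langle h_L,c_i\rangle|\ll(L^{-1}+o(1))R\,\|c_i\|+O_L(R\,\|\nabla c_i\|).
\]
Here $\|c_i\|\ll\|h_L\|\ll R\sqrt{\log L}$, and the mean of $\sqrt{\cD_i}$ over $i\le N$ is $O_L(R/\sqrt N)$. Letting $N\to\infty$ and then $l\to\infty$ proves \eqref{corr}.
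\end{proof}

\subsection{Proof of Theorem \ref{main}}
For the initial measures $\phi\mu$, the invariance principle for the flow follows from Theorem \ref{discrete} and Proposition \ref{lln} by a random change of time \cite[\S14]{Bi}. The time change divides the covariance $\bar\tau\Sigma$ by $\bar\tau$. The convergence is uniform in $p$ and $\phi$ for fixed $l$.

It suffices to prove the second statement of the theorem, since the first is the case $s=1$. By approximation in $\mathrm L^1$ we may assume that $\Lambda$ has a continuous density of compact support. By Lemma \ref{directions}, the initial conditions which lie on a flight with $\kappa>L$ have $\Lambda^{(s)}$-measure $O(1/L)$.

For the remaining ones, the first collision occurs within time $L$. Its law has a density with respect to $\mu$ which is $O_L(s^{-2})$ and is supported on $O_L(s^2)$ scatterers. On the atoms of $\cF_l$ this density oscillates by $o(s^{-2})$ as $l\to\infty$, uniformly for $s\ge s_0$. So, up to an arbitrarily small error in total variation, this law is a positive combination of measures $\phi\mu$, with coefficients of bounded sum. The theorem follows. \qed

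\end{document}
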